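\documentclass[12pt,leqno]{article}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bpf}{\noindent{\sc Proof} : }
\newcommand{\epf}{\hfill$\diamondsuit$\medskip}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The rate of Muller's ratchet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Fleming--Viot model of Muller's ratchet with population size $N$, mutation rate $\lambda$ and selection coefficient $\alpha$, and we put $\theta=\lambda/\alpha$. We identify the exponential order of the click time, and of the click rate, as $N\alpha\to\infty$ with $\theta$ fixed. When $\theta\to\infty$, the exponent of the click time is $c_*N\alpha e^{-\theta}/\log\theta$ whenever this quantity diverges, where $c_*$ is the value of a variational problem with delay. When $\theta-\log(N\alpha)\gg\log^2\theta$ and $N\alpha\ge1$, the ratchet is fast, and we prove the travelling wave formula of Rouzine, Wakeley and Coffin for its speed.
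\end{abstract}

\section{Introduction}

Without recombination, a child carries every deleterious mutation of its parent. Selection may protect the least loaded individuals for a long time, but once they are lost by chance nothing restores them. Each such loss is a click of Muller's ratchet, and the biological weight of the mechanism depends on how often clicks occur. The question goes back to Haigh \cite{hai}, whose model has three parameters: the population size $N$, the mutation rate $\lambda$, and the cost $\alpha$ of one mutation.

We study the diffusion version of Etheridge, Pfaffelhuber and Wakolbinger \cite{epw}. The frequency $X_k$ of the class with $k\ge0$ mutations solves
\begin{equation}\label{sde}
dX_k=\big[\alpha(M_1-k)X_k+\lambda(X_{k-1}-X_k)\big]dt+\sum_{l\ne k}\sqrt{X_kX_l/N}\,dB_{k,l}.
\end{equation}
Here $X_{-1}=0$, $M_1=\sum_kkX_k$, and the $B_{k,l}=-B_{l,k}$, $k>l$, are independent Brownian motions. The initial condition $x$ is always a probability on $\mathbb Z_+$ with a finite moment of some order larger than $2$. Let $\kappa(t)=\min\{k:X_k(t)>0\}$ be the best class. The click time and the lower and upper click rates are
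$$T_0=\inf\{t\ge0:X_0(t)=0\},\qquad r_-=\liminf_{t\to\infty}\frac{\E_x\kappa(t)}t,\qquad r_+=\limsup_{t\to\infty}\frac{\E_x\kappa(t)}t .$$

Audiffren and Pardoux \cite{ap} proved that $\E_xe^{\rho T_0}<\infty$ for some unspecified $\rho>0$. Mariani, Pardoux and Velleret \cite{mpv} obtained exponential convergence to a unique quasi--stationary distribution. Heinzel, Pfaffelhuber and Wakolbinger \cite{hpw} computed the $1/N$ correction to the moments of $X(t)$ at a fixed time. Click rates are known for the tournament ratchet, in which the best class is autonomous \cite{gsw,isw}. For \eqref{sde} their asymptotics are described as open in \cite{hpw,isw}, and they are the subject of this paper.

We write
$$\theta=\frac\lambda\alpha,\qquad \nu=N\alpha,\qquad n=\nu e^{-\theta},\qquad L=\log\theta,\qquad S=\frac nL,$$
and $\pi$ for the Poisson law with mean $\theta$. Two constants appear in the results. For a continuous path $\zeta:[0,\tau]\to\ell^1_+\setminus\{0\}$ with total mass $|\zeta|$, let
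$$I(\zeta)=\frac12\int_0^\tau\sum_{k\ge0}\frac{u_k^2}{|\zeta|\,\zeta_k}\,dt,\qquad u_k=\dot\zeta_k+k\zeta_k-\theta\zeta_{k-1},$$
with $0/0=0$, and $I=\infty$ unless every $\zeta_k$ is absolutely continuous. Define
$$I_*(\theta)=\inf\{I(\zeta):\tau>0,\ \zeta(0)=\pi,\ \zeta_0(\tau)=0\},\qquad
c_*=\inf\ 2\int_0^\tau\Big(\frac{y'(t)}{y(t-1)}\Big)^2dt .$$
The second infimum is over $\tau>0$ and nonincreasing Lipschitz functions $y$ which equal $1$ on $(-\infty,0]$ and first vanish at $\tau$. We shall see that $0<I_*(\theta)<\infty$ and $2e^{-2}\le c_*\le24-16\sqrt2<1.38$. We consider sequences of parameters of two kinds, each with its exponent $\Phi$:
\begin{itemize}
\item[(i)] $\theta$ is fixed and $\nu\to\infty$; then $\Phi=\nu I_*(\theta)$;
\item[(ii)] $\theta\to\infty$ and $S\to\infty$; then $\Phi=c_*S$.
\end{itemize}

\begin{theorem}\label{th1}
Assume (i) or (ii), let $t_\theta=\alpha^{-1}\log(e+\theta)$ and $\ep\in(0,1)$. Eventually, for all $t\ge0$,
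\begin{align*}
\sup_x\P_x(T_0>t)&\le(1+\ep)\exp\big(-e^{-(1+\ep)\Phi}\,t/t_\theta\big),\\
\P_\pi(T_0>t)&\ge(1-\ep)\exp\big(-e^{-(1-\ep)\Phi}\,t/t_\theta\big).
\end{align*}
\end{theorem}

Thus $\log(\E_\pi T_0/t_\theta)\sim\Phi$, and the critical value of $\rho$ for the finiteness of $\E_\pi e^{\rho T_0}$ is $t_\theta^{-1}e^{-(1+o(1))\Phi}$. Comparing the two cases along a diagonal sequence gives
$$I_*(\theta)\sim c_*e^{-\theta}/\log\theta\qquad(\theta\to\infty).$$
The same exponent governs the long run.

\begin{theorem}\label{th2}
Assume (i), or (ii) with $n\ge\theta^3$. Then $\log(r_\pm/\alpha)\sim-\Phi$, uniformly in the initial condition.
\end{theorem}

\begin{theorem}\label{th3}
Assume that $\theta\to\infty$, $\nu\ge1$ and $(\theta-\log\nu)/\log^2\theta\to\infty$. Let $v\in(0,1]$ solve
$$1-\frac v2\Big(\log^2\frac ev+1\Big)=\frac{\log\nu}\theta .$$
Then $r_\pm\sim\lambda v$, uniformly in the initial condition.
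\end{theorem}

The formula in Theorem \ref{th3} was derived non--rigorously in \cite{rwc,rbw}. For beneficial mutations in a different regime, a rigorous analysis of the wave is due to Schweinsberg \cite{sch}. In the slow regime, one--dimensional approximations predict an exponent proportional to $n$. Neher and Shraiman \cite{ns} observed that the mean fitness reacts to the best class with a delay of order $\log\theta$, so that the coefficient of $n$ must depend on $\theta$, and they evaluated it by minimizing a path integral action numerically. Their picture underlies our treatment of case (ii).

It is suggested in \cite{hpw} that clicks become rare on the time scale $t_\theta$ as soon as $n$ is large. By Theorem \ref{th1} and Corollary \ref{upper}, the exact condition as $\theta\to\infty$ is $n/\log\theta\to\infty$. If the parameter $\gamma=\theta/\log(N\lambda)$ of \cite{epw} is fixed and $N\lambda\to\infty$, Theorem \ref{th2} covers every $\gamma<1$ and Theorem \ref{th3} every $\gamma>1$. In particular, the power law found in \cite{epw} for $1/2<\gamma<1$ and moderate $N\lambda$ does not persist in the limit.

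Some questions remain. We obtain no prefactor in the slow regime, and we do not prove that $r_-=r_+$. Nor do we determine $r_\pm$ in the window $-3\log\theta\le\theta-\log\nu\le O(\log^2\theta)$.

The main difficulty is that no finite set of coordinates is autonomous. We therefore test $X$ against solutions of a linear backward equation. Section 2 introduces the resulting martingales and controls $M_1-\kappa$. In Section 3 we force a click by selecting against the best class, and in Section 4 we bring the process close to $\pi$. Sections 5 and 6 treat cases (ii) and (i), and Section 7 concludes the proofs of Theorems \ref{th1} and \ref{th2}. Theorem \ref{th3} is proved in Section 8, which relies only on Section 2.

\section{Preliminary results}

We measure time in units of $1/\alpha$, so that $(N,\alpha,\lambda)$ becomes $(\nu,1,\theta)$. Constants $C,c>0$ may change from line to line. We write $\la x,f\ra=\sum_kx_kf(k)$, $G_x(z)=\sum_kx_kz^k$, $G_t=G_{X(t)}$, and $[\,\cdot\,]$ for quadratic variation.

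\subsection{Some martingales}

We take the following from \cite[Theorem 3, Section 2 and Lemma 3.2]{ap}. Equation \eqref{sde} has a unique weak solution, which is continuous and strong Markov. If $M_2$ is the variance of $X$, then
\begin{equation}\label{M1}
dM_1=(\theta-M_2)\,dt+\sqrt{M_2/\nu}\,dB .
\end{equation}
The overshoot $O=\sup_{t\ge0}(M_1(t)-M_1(0)-\theta t)$ satisfies
\begin{equation}\label{over}
\P(O\ge a)\le e^{-2\nu a},\qquad a>0 .
\end{equation}

For each $j$, $e^{-\int_0^tM_1}\sum_{k\le j}X_k$ is a nonnegative supermartingale, so $\kappa$ is nondecreasing. At any stopping time we may \emph{recentre}, that is, relabel the classes so that $\kappa=0$; this does not change the equation. We call $\ell=M_1-\kappa$ the \emph{lead}. By \eqref{M1}, $M_1(t)-\theta t$ is a supermartingale and $\E\int_0^tM_2\le\ell(0)+\theta t$.

Let $\A f(k)=\theta f(k+1)-kf(k)$. Suppose that $f(t,k)$ is bounded and absolutely continuous in $t$, with $|\partial_tf|\le c(t)(1+k)$ for an integrable $c$. Then
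\begin{equation}\label{ito}
d\la X,f\ra=\la X,\partial_tf+\A f+(M_1-\theta)f\ra\,dt+d\M^f,
\end{equation}
where $d[\M^f,\M^g]=\nu^{-1}(\la X,fg\ra-\la X,f\ra\la X,g\ra)\,dt$. The process $Z(t)=X(t)\exp\int_0^t(\theta-M_1)$ has mass $|Z(t)|\le e^{\theta t}$ and satisfies
\begin{equation}\label{lin}
d\la Z,f\ra=\la Z,\partial_tf+\A f\ra\,dt+d\M,\qquad d[\M]\le\nu^{-1}|Z|\la Z,f^2\ra\,dt .
\end{equation}

For $x_0>0$ put $\rho_x(z)=e^{-\theta z}G_x(z)/x_0$, so that $\rho_\pi\equiv1$, and
$$\G_\eta=\{x:\rho_x\le1+\eta\text{ on }[0,1]\},\qquad \NN_\eta=\{x:|\rho_x-1|\le\eta\text{ on }[0,1]\}.$$
Whenever times $t\le T$ are given, $z$ stands for $e^{t-T}$. The function $z^ke^{-\theta z}$ solves $\partial_tf+\A f=0$. This is the explicit solvability of the noiseless system \cite{epw}, which is also the source of the martingales in \cite{hpw}. Define
$$U(t)=\frac{Z_0(t)}{x_0},\qquad V(t)=\frac{\pi_0|Z(t)|}{x_0},\qquad W^T_t=V(t)e^{\theta(1-z)}G_t(z).$$
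Then $U$ and $W^T$ are martingales, $d[U]\le n^{-1}UV\,dt$, and $W^T_T=V(T)$. Before $T_0$ we have $X_0=\pi_0U/V$ and $W^T_t=U(t)\rho_{X(t)}(z)$.

Let $\mu$ be the probability on $[0,\infty)$ with $\mu([0,\xi])=\exp(-\theta e^{-\xi})$. As $\theta\to\infty$, it is concentrated on $L+O(1)$. Put $U=1$ at negative times. Applying \eqref{lin} to $z^ke^{-\theta z}\one_{k\ge1}$, which is at most $1/\theta$, gives
\begin{equation}\label{delay}
W^T_t=\int U\big((T-\xi)\wedge t\big)\mu(d\xi)+W^T_0-1+\M^T_t,\qquad d[\M^T]\le\frac{VW^T}{n\theta}\,dt .
\end{equation}

\subsection{A recurrence property of the lead}

Let $\Lambda=1+\theta+\log\nu$.

\begin{lemma}\label{lead}
Let $\nu\ge1$. There are absolute constants $C_0,C,C_p$ such that, for every initial condition:
\begin{itemize}
\item[(a)] the hitting time of $\{\ell\le C_0\Lambda\}$ has mean at most $C$;
\item[(b)] $\limsup_{t\to\infty}\|\ell(t)\|_p\le C_p\Lambda$ for each $p\ge1$;
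\item[(c)] with probability at least $1/4$, $X_\kappa\ge1/(C\nu\Lambda)$ at some time before $C$.
\end{itemize}
\end{lemma}

\bpf
We use the function $g_0$ equal to $s\log s-s$ on $[0,1]$ and to $-1$ on $[1,\infty)$.

(a) Recentre, and suppose that $\ell_0=M_1(0)>C_0\Lambda$, with $C_0$ large. Let $Y=\sum_{k\le\ell_0/2}X_k$. Let $\sigma$ be the first time at which $Y=0$ or $M_1\notin(3\ell_0/4,2\ell_0)$. Before $\sigma$, the drift of $Y$ is $\beta\ell_0Y$ with $\beta\in[1/8,2]$. So, with $s=\nu\ell_0Y$, the drift of $g(s)$ is $\ell_0(\beta sg'+\frac12s(1-Y)g'')$.

For $g=\log(8+s)$ the bracket is at least $s/(16(8+s))$. For $g=g_0$ it vanishes on $s>1$, and on $s<1$ it is at least $\frac14-2s|\log s|\ge\frac18-Cs$. For $g=g_0+K\log(8+s)$, with $K$ a large absolute constant, it is therefore at least $1/8$. Hence
$$\E\sigma\le C\ell_0^{-1}\log(\nu\ell_0)\le C(\Lambda/\ell_0)^{1/2}\le1 .$$
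In each of the three ways of stopping, $\ell(\sigma)\le3\ell_0/4+2(\theta\sigma+O)$. Thus $\E\ell(\sigma)\le7\ell_0/8$.

Repeat this step, obtaining leads $\ell_0,\ell_1,\dots$, until the first index $i_*$ with $\ell_{i_*}\le C_0\Lambda$; it is a.s. finite. By Jensen's inequality, each step multiplies $(\Lambda+\ell_i)^{-1/2}$ by at least $1+c$ in conditional mean. This quantity never exceeds $\Lambda^{-1/2}$, so $\E\sum_{i<i_*}(\Lambda+\ell_i)^{-1/2}\le C\Lambda^{-1/2}$. Summing the bounds on the durations proves (a).

(b) By (a) and the Markov property, $\ell$ visits $[0,C_0\Lambda]$ during $[t-j,t]$, except with probability $Ce^{-cj}$. With \eqref{over} this gives
$$\P(\ell(t)>C_0\Lambda+(\theta+1)j)\le Ce^{-cj},\qquad 1\le j\le t.$$
Larger values contribute $o(1)$ to the $p$--th moment, since $\ell(t)\le\ell(0)+\theta t+O$.

(c) By (a) it suffices to obtain probability $1/2$ within one time unit, starting from $\kappa=0$ and $\ell\le C_0\Lambda$. Let $a\le1/2$. While $\kappa=k$, the drift of $X_k$ is at most $\ell X_k$. So the $[0,1]$--valued process $-g_0(X_k/a)$ has drift at most $\ell-(4\nu a)^{-1}\one_{X_k<a}$. Summing over $k$,
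$$\E\int_0^1\one_{X_\kappa<a}\,dt\le4\nu a\,\E\Big(1+\kappa(1)+\int_0^1\ell\,dt\Big)\le C\nu a\Lambda .$$
Choose $a$ so that the right side is $1/2$.
\epf

\section{Forcing a click}

We shall use the entropy inequality
\begin{equation}\label{ent}
\Q(E)\log(1/\P(E))\le\E_\Q\log(d\Q/d\P)+\log2 .
\end{equation}
Fix $0\le t_1<t_2$ and a measurable $s:[0,t_2]\to[0,1]$ which vanishes after $t_1$. Let $\bar z(t)=\exp(-\int_0^ts)$. For $t\le T\le t_2$ define
\begin{gather*}
w(0)=\frac1{\bar z(t)}\int_{[0,T-t]}\bar z(T-\xi)\mu(d\xi),\qquad w(k)=z^ke^{-\theta z}\quad(k\ge1),\\
F^T_t=\frac{\pi_0\bar z(T)X_0(t)}{\bar z(t)\la X(t),w\ra}.
\end{gather*}
Then $\partial_tw+\A w=s\one_{k=0}w$ and $F^T_T=X_0(T)$. Since $s\le1$, we have $w(0)\ge ze^{-\theta z}\ge w(k)$. Moreover, for every initial condition,
\begin{equation}\label{F0}
F^T_0\le\frac{\pi_0\bar z(T)}{\bar v(T)}\le1,\qquad\text{where}\quad\bar v(T)=\int_{[0,T]}\bar z(T-\xi)\mu(d\xi).
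\end{equation}

\begin{proposition}\label{force}
Let
$$\mathcal E=\frac\nu2\int_0^{t_1}s(T)^2F_0^T\,dT+\frac{8\nu}{t_2-t_1}\sup_{t_1\le T\le t_2}F^T_0,\qquad q=2\exp\big(\theta(1-e^{t_1-t_2})\big)F_0^{t_2}.$$
If $q<1$, then $\P_x(T_0\le t_2)\ge\exp\big(-(\mathcal E+\log2)/(1-q)\big)$.
\end{proposition}

\bpf
Let $P_t=X_0(t)/G_t(e^{t-t_2})$ and $\sigma=\inf\{t\ge t_1:P_t\ge1/2\}$. Put $s_2=4(t_2-t)^{-1}\one_{t_1\le t<\sigma}$. On any interval $[0,t']$ with $t'<t_2$, let $\Q$ be the Girsanov transform of $\P_x$ which adds $-(s+s_2)X_k(\one_{k=0}-X_0)$ to the drift of $X_k$. Its relative entropy is $\frac\nu2\E_\Q\int(s+s_2)^2X_0(1-X_0)\,dt$.

By \eqref{ito} and It\^o's formula, the $\Q$--drift of $F^T$ is $F^T$ times
$$-s_2\Big(1-\frac{w(0)X_0}{\la X,w\ra}\Big)+\frac{\la X,w(w-w(0))\ra}{\nu\la X,w\ra^2}.$$
Both terms are nonpositive. (The sign of the second one is an instance of Gillespie's selection against variance \cite{gil}.) So $F^T$ is a supermartingale, and $\E_\Q X_0(T)\le F_0^T$.

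For $t\ge t_1$ we have $P_t\le\exp(\theta(1-e^{t_1-t_2}))F^{t_2}_t$, whence $\Q(\sigma\le t')\le q$. For $t_1\le t<\sigma\wedge T$ we have $w(0)X_0/\la X,w\ra=X_0/G_t(z)\le P_t\le1/2$. Therefore
$$\E_\Q[X_0(T);T<\sigma]\le F_0^T\Big(\frac{t_2-T}{t_2-t_1}\Big)^2,\qquad t_1\le T\le t'.$$
It follows that the entropy is at most $\mathcal E$, and that $\Q(X_0(t')\le t_2-t')\ge1-q-o(1)$ as $t'\uparrow t_2$. Apply \eqref{ent} and let $t'\uparrow t_2$, using the continuity of $X_0$.
\epf

Part (a) below is an explicit form of the theorem of \cite{ap}.

\begin{corollary}\label{upper}
(a) For all $\nu$, $\theta$ and $x$, with $t_1=4e^{\theta+1}/\theta$,
$$\P_x(T_0\le t_1+1)\ge\tfrac14e^{-\nu(t_1+16)}.$$
(b) For each $\ep>0$ there is $C_\ep$ such that, for $\theta\ge C_\ep$ and all $\nu$ and $x$,
$$\P_x(T_0\le C_\ep L)\ge\tfrac14e^{-(c_*+\ep)S}.$$
\end{corollary}

\bpf
(a) Take $s=1$ on $[0,t_1]$ and $t_2=t_1+1$. The density of $\mu$ is at least $\theta e^{-\theta-\xi}$, so $\bar v(t_2)\ge\theta t_1e^{-\theta-t_2}$. By \eqref{F0}, $q\le1/2$ and $\mathcal E\le\nu(t_1/2+8)$.

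(b) Choose $y$ whose cost is within $\ep/4$ of $c_*$, and let $\tau$ be its first zero. Choose $\tau_1<\tau$ with $32y(\tau_1)^2/y(\tau_1-3/4)^2<\ep/4$. Set $t_1=(2+\tau_1)L$, $t_2=t_1+L/4$, and $\bar z(t)=y(t/L-2)^2$ for $t\le t_1$. Then $s=O(1/L)$, so $s\le1$ for large $\theta$. Since $\mu$ concentrates at $L$, $\bar v(T)=y(T/L-3)^2+o(1)$ uniformly on $[2L,t_2]$. Now \eqref{F0} gives $\mathcal E\le(c_*+\ep/2+o(1))S$ and $q=O(\exp(-\theta^{3/4}))$.
\epf

Let us also check the bounds on $c_*$. The solution of $y'(t)=-(2-\sqrt2)y(t-1)$ first vanishes at $t=2$, and its cost is $24-16\sqrt2$. The lower bound is the classical non--oscillation argument for delay equations. If $a(t)=-y'(t)/y(t-1)$ has $\int a^2<e^{-2}$, then $\int_{t-1}^ta<1/e$ for all $t$. The ratio $\varrho(t)=y(t-1)/y(t)$ satisfies $\log\varrho(t)=\int_{t-1}^ta\varrho$, so it never reaches $e$, and $y$ cannot vanish.

\section{Reaching the Poisson profile from any initial condition}

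Under the hypotheses of Theorem \ref{th2} we have $\Lambda\to\infty$, $\Lambda^2=o(n)$ and $\Lambda^2=o(\Phi)$; in case (i) the last relation uses $I_*>0$, proved in Section 6.

\begin{proposition}\label{relax}
Let $\eta>0$, $\nu\to\infty$ and $\Lambda^2=o(n)$. Eventually, from any initial condition and with probability at least $e^{-C\Lambda^2}$, the recentred process visits $\NN_\eta$ before time $C\Lambda$.
\end{proposition}

\bpf
By Lemma \ref{lead}(c) we may assume that $t_1:=\log(1/x_0)\le C\Lambda$. Let $t_2=t_1+\Lambda$, and use the size--biased law $\Q=U(t_2)\P$. Since $U(t_2)\le e^{\theta t_2}/x_0\le e^{C\Lambda^2}$, it is enough to prove that $\Q(X(t_2)\in\NN_\eta)\to1$.

Under $\Q$, $X_0$ stays positive and $\rho^T_t=W_t^T/U(t)$ is a positive local martingale. Since $G(z^2)\le G(z)$,
$$d[\log\rho^T]=\frac1\nu\Big(\frac{G_t(z^2)}{G_t(z)^2}-\frac2{G_t(z)}+\frac1{X_0}\Big)dt\le\frac{dt}{\nu X_0}.$$
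For $T\in[t_1,t_2]$ we get $\E_\Q[\pi_0/X_0(T)]\le\rho_0^T\le1+e^{-T}/x_0\le2$. So $\Gamma=\int_{t_1}^{t_2}dt/(\nu X_0)$ has mean at most $2\Lambda/n$, and $\Q(\Gamma\le1/\Lambda)\to1$.

For $T\ge t_2$ we have $e^{t_1-T}\le\pi_0/\nu$, so that
$$1-1/\nu\le\rho^T_{t_1}\le1+\pi_0/(\nu X_0(t_1)).$$
Hence $\sup_{T\ge t_2}|\rho^T_{t_1}-1|\to0$ in probability. For each such $T$, the exponential martingale inequality gives
$$\Q\big(|\log\rho^T_{t_2}-\log\rho^T_{t_1}|>\eta/4,\ \Gamma\le1/\Lambda\big)\le Ce^{-c\eta^2\Lambda}.$$
Take a union bound over the $T$ for which $e^{t_2-T}$ lies on a grid of $[0,1]$ with mesh $\lceil\Lambda^2\rceil^{-1}$. The other values of $z$ are controlled by the monotonicity of $G$, because $\theta/\Lambda^2\to0$.
\epf

\section{The case of large $\theta$}

In this section we assume (ii). We first bound $V$ by the recent maximum of $U$.

\begin{lemma}\label{Vbound}
Fix $\eta,\delta\in(0,1/2]$ and $R,K>1$. Let $U^*(t)$ be the maximum of $U$ on $[t-(1+\delta)L,t]$. Let $\tau_K$ be the minimum of $RL$ and the exit time of $U$ from $[1/K,K]$. Eventually, for every $x\in\G_\eta$ and outside an event of probability $e^{-n}$,
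$$W_t^T\le(1+\eta\one_{t<2L}+\eta/4)\,U^*(t)\qquad\text{for all }t\le\tau_K,\ T\ge t .$$
\end{lemma}

\bpf
Stop also when $\sup_{T\ge t}W^T_t$ reaches $4K$. Up to stopping, $[\M^T]\le16K^2RL/(n\theta)$ in \eqref{delay}. So, outside an event of probability $e^{-n}$, $\M^T\le\theta^{-1/4}$ for all $T$ in the grid $\theta^{-2}\mathbb Z\cap[0,(R+3)L]$.

Let $L'=(1+\delta/2)L$, so that $\mu((L',\infty))\le\theta^{-\delta/2}$. We always have $W_0^T=\rho_x(e^{-T})\le1+\eta$. For $T\ge L'$ we have the better bound
$$W_0^T\le1+\theta e^{-T}G_x(1/\theta)/x_0=1+o(1).$$
By \eqref{delay}, for $T$ in the grid and $t\le T$ before stopping,
$$W_t^T\le\max_{[t-L',t]}U+\eta\one_{T<L'}+o(1).$$

For any $T'\ge t$, let $T$ be the largest grid point not exceeding $T'$. Since $G$ is increasing and $V'\le\theta V$, we have $W^{T'}_t\le e^{1/\theta}W^T_{t\wedge T}$. (If $T'$ lies beyond the grid, use $\theta e^{t-T}\le1/\theta$.) If $T<L'$, then $t<(1+\delta)L$ and $U^*(t)\ge1$. This proves the claimed bound up to stopping. The bound is smaller than $4K$, so the additional stopping does not occur.
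\epf

\begin{proposition}\label{stay}
For each $\ep>0$ there is $\eta>0$ such that eventually, for all $x\in\G_\eta$ and $t\ge0$,
$$\P_x(T_0>t)\ge\big(1-e^{-(c_*-2\ep)S}\big)^{1+t/L}.$$
\end{proposition}

\bpf
We may assume that $2\ep<c_*$. We choose $\eta$ small and $A$ large, and then large integers $m$ and $R$, with $m$ even. By the strong Markov property it suffices to show that, with probability at least $1-e^{-(c_*-2\ep)S}$, $X$ is in $\G_\eta$ at some time in $[2L,RL]$ before $T_0$.

Let $\delta=1/m$ and $t_j=j\delta L$. Let $D_j$ be the maximum of $|\log U(t)-\log U(t_j)|$ on $[t_j,t_{j+1}]$, with $D_j=0$ for $j<0$. These quantities refer to the process stopped as soon as one of the following occurs:
\begin{itemize}
\item[(a)] the current $D_j$ reaches $\eta$;
\item[(b)] $t=t_j$ and $D_{j-m/2}+\dots+D_{j-1}\ge A$;
\item[(c)] $t=RL$;
\item[(d)] $V$ exceeds $(1+2\eta)U^*$.
\end{itemize}
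Lemma \ref{Vbound} applies with $K=2e^{\eta Rm}$, and it excludes (d) outside an event of probability $e^{-n}$. Put
$$\Sigma_j=D_{j-m-1}+\dots+D_{j-1},\qquad \mathcal C=\sum_j\frac{D_j^2e^{-\Sigma_j}}{2\delta}.$$
If $t_j$ precedes the stopping time, then $\Sigma_j\le3A$.

\emph{Step 1: $\mathcal C$ is unlikely to be large.} On $[t_j,t_{j+1}]$, before stopping, $U^*/U\le e^{\Sigma_j+2\eta}$. Since $d[\log U]\le V\,dt/(nU)$, the bracket of $\log U$ increases there by at most $v_j=\delta e^{4\eta+\Sigma_j}/S$. For $d\le\eta$, therefore,
$$\P(D_j\ge d\mid\mathcal F_{t_j})\le2e^{-(d-v_j/2)_+^2/2v_j}\le4e^{-d^2/2v_j}.$$
Hence $\E[\exp((1-\eta)D_j^2/2v_j)\mid\mathcal F_{t_j}]\le4/\eta$, and
\begin{equation}\label{cost}
\P(\mathcal C\ge c_*-\ep)\le(4/\eta)^{Rm}\exp\big(-(1-\eta)e^{-4\eta}(c_*-\ep)S\big).
\end{equation}

\emph{Step 2: failure makes $\mathcal C$ large.} In case (a), $\mathcal C\ge m\eta^2e^{-3A}/2\ge c_*$ if $m$ is large.

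In case (b), let $\omega=D_j/\delta$ on $[j\delta,(j+1)\delta)$ and $y(t)=\exp(-\frac12\int_0^t\omega)$. On that interval $\int_{t-1-2\delta}^t\omega\ge\Sigma_j$. So, up to the rescaled stopping time,
$$2\int\Big(\frac{y'(t)}{y(t-1-2\delta)}\Big)^2dt=\frac12\int\omega(t)^2\exp\Big(-\int_{t-1-2\delta}^t\omega\Big)dt\le\mathcal C .$$
During the last half unit of time, $y$ has been divided by at least $e^{A/2}$. Extending it linearly to zero in time $1/2$ thus adds at most $4e^{-A}$ to the left side. By scaling, the infimum with delay $1+2\delta$ is $c_*/(1+2\delta)$. Hence $\mathcal C\ge c_*/(1+2\delta)-4e^{-A}\ge c_*-\ep$.

In case (c), suppose first that $\Sigma_j\le\eta/8$ for some $j\in[2m,Rm]$. Then $U^*(t_j)\le e^{\eta/4}U(t_j)$, and Lemma \ref{Vbound} gives $\rho_{X(t_j)}\le(1+\eta/4)e^{\eta/4}\le1+\eta$, which is the desired return. Otherwise there are at least $(R-2)/2$ disjoint blocks of $m+1$ indices on which the $D_j$ add up to more than $\eta/8$. By the Cauchy--Schwarz inequality each contributes at least $\eta^2e^{-3A}/256$ to $\mathcal C$. So $\mathcal C\ge c_*$ if $R$ is large.

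The probability of failure is thus at most \eqref{cost} plus $e^{-n}=e^{-LS}$.
\epf

\section{The case of fixed $\theta$}

In this section we assume (i), and constants may depend on $\theta$. We follow the scheme of Freidlin and Wentzell \cite{fw}. The degeneracy and the infinite dimension require the arguments below. Note that $I$ is unchanged when $\zeta$ is multiplied by a constant.

Let $\Theta_t$ be the linear flow on $\ell^1$ given by $u=0$. The generating function of $\Theta_tx$ is $G_x(ze^{-t})\exp(\theta z(1-e^{-t}))$. So $\Theta_t\pi=\pi$, $\|\Theta_t\|\le e^\theta$, and for a probability $x$,
\begin{equation}\label{free}
\|\Theta_tx-x_0e^\theta\pi\|_1\le(1+\theta)e^{\theta-t}.
\end{equation}
By the Cauchy--Schwarz inequality, $\sum_k|u_k|\le|\zeta|\sqrt{2i}$, where $I=\int i\,dt$. If $|\zeta(0)|=1$, the formula of Duhamel and Gronwall's lemma give
\begin{equation}\label{duh}
\|\zeta(t)-\Theta_t\zeta(0)\|_1\le e^\theta\Big(\exp\big(e^\theta\sqrt{2tI(\zeta)}\big)-1\Big).
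\end{equation}
Apply \eqref{free} and \eqref{duh} on consecutive intervals of a large fixed length. A path from $\pi$ with small enough action keeps $\zeta_0>0$ on each of them, and ends it with $\zeta_0\ge\pi_0|\zeta|/2$. Hence $I_*>0$. The path with $\zeta_0=\pi_0(1-t)^2$ and $u_k=0$ for $k\ge1$ shows that $I_*<\infty$.

\begin{proposition}\label{fixup}
For each $\ep>0$ there are $\eta,\tau>0$ such that, for large $\nu$ and all $x\in\NN_\eta$, $\P_x(T_0\le\tau+1)\ge e^{-\nu(I_*+4\ep)}$.
\end{proposition}

\bpf
Take $\zeta$ on $[0,\tau]$ with $\zeta(0)=\pi$, $\zeta_0(\tau)=0$ and $I(\zeta)\le I_*+\ep$. For $\beta>0$, the path $\zeta+\beta\pi$ has the same $u$ and no larger action. Let $\tilde\zeta$ be obtained from it by replacing $u_k$ with $0$ for $k>K$. This changes only the coordinates $k>K$, by at most $e^\theta\int\sum_{k>K}|u_k|$ in $\ell^1$. So $I(\tilde\zeta)\le I_*+2\ep$ for large $K$.

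The functions $a_k=u_k\one_{k\le K}/\tilde\zeta_k$ are square integrable. Let $\Q$ add $X_k(a_k-\la X,a\ra)$ to the drift of $X_k$. Under $\Q$, the process $X\exp\int(\theta-M_1+\la X,a\ra)$ has bounded mass and satisfies \eqref{lin} with $\A+a$ in place of $\A$. Test it against bounded solutions of the backward equation. Each bounded linear functional of it at time $t$ then has variance $O(1/\nu)$, and its mean is given by the linear equation which $\tilde\zeta$ solves. Consequently $X(t)\to\tilde\zeta(t)/|\tilde\zeta(t)|$ in $\Q$--probability, as $\nu\to\infty$ and $x\to\pi$ in $\ell^1$. The entropy of $\Q$ is at most
$$\frac\nu2\int_0^\tau\sum_ka_k^2\,\E_\Q X_k\,dt=\nu\big(I(\tilde\zeta)+o(1)\big).$$

As $\eta\to0$, the set $\NN_\eta$ shrinks to $\pi$ in $\ell^1$, by the continuity theorem for generating functions. By \eqref{ent}, with probability at least $e^{-\nu(I_*+3\ep)}$ we have $X_0(\tau)/G_\tau(1/e)\le C_\zeta\beta$. From such a state apply Proposition \ref{force} with $t_1=0$ and $t_2=1$. Here $F_0^T\le C_\zeta\beta$, so a click follows with probability at least $e^{-\ep\nu}$, provided $\beta$ is small.
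\epf

\begin{proposition}\label{fixlow}
Let $\tau_\delta=\inf\{t:X_0(t)\le\delta\}$. For each $\ep>0$ there are $\delta>0$ and an integer $R'$ such that, as $\nu\to\infty$,
$$\sup_x\P_x(R'<\tau_\delta\le R'+1)\le e^{-\nu(I_*-2\ep)},\qquad\sup_{x:\,x_0\ge\pi_0/2}\P_x(\tau_\delta\le R')\to0 .$$
\end{proposition}

\bpf
Let $\delta<e^{-3\theta}/8$ be small, let $R$ be a large integer, and $R'=R+\lceil\delta^{-1/2}\rceil$.

For the second claim, note that $U$ and $W^T$ have brackets $O(1/\nu)$ on $[0,R']$, and $W_0^T\le1/x_0$. With probability tending to one, $U\ge1/2$ on $[0,R']$ and $V\le2/x_0$ at integer times. Then $V\le2e^\theta/x_0$ throughout, and $X_0=\pi_0U/V\ge e^{-3\theta}/8$. We prove the first claim in three steps.

\emph{Step 1: a bound on $M_1$.} Before $\tau_\delta$ we have $M_2\ge\delta M_1^2$. Let $m(t)=\sqrt{8\theta/\delta}+8/(\delta t)$, so that $\theta-m'\le\delta m^2/8$. By \eqref{M1}, the process $\Xi=e^{\nu(M_1-m)}$ has drift at most $\nu\Xi\delta(m^2/8-M_1^2/2)$. This is nonpositive when $M_1\ge m/2$, and at most $1$ otherwise. Also $\Xi(0+)=0$. So $M_1\le m+I_*$ up to $R'\wedge\tau_\delta$, except with probability $R'e^{-\nu I_*}$. Together with \eqref{over}, this allows us to assume that $M_1\le B:=C\delta^{-1/2}$ on $[R'-R,R'+1]$.

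Restart $Z$ at time $R'-R$. Its path then belongs to the closed set $\mathcal K\subset C([0,R+1],\ell^1_+)$ defined by the following conditions:
\begin{itemize}
\item $e^{-B(R+1)}\le|\zeta|\le e^{\theta(R+1)}$ and $\sum_kk\zeta_k\le B|\zeta|$ at all times;
\item $\zeta_0\ge\delta|\zeta|$ on $[0,R]$, and $\zeta_0\le\delta|\zeta|$ at some time in $[R,R+1]$.
\end{itemize}

\emph{Step 2: $\limsup\nu^{-1}\log\sup_x\P_x(Z\in\mathcal K)\le-\inf_{\mathcal K}I$.} Paths in $\mathcal K$ take values in a fixed compact subset of $\ell^1$. Each $Z_k$ has bounded drift, and a bracket with density $O(1/\nu)$. So the laws of $Z$, restricted to $\mathcal K$, are exponentially tight, uniformly in $x$. For $f$ with finitely many nonzero $C^1$ coordinates, let
$$J_f(\zeta)=\la\zeta,f\ra\Big|_0^{R+1}-\int_0^{R+1}\Big(\la\zeta,\partial_tf+\A f\ra+\frac12|\zeta|\la\zeta,f^2\ra\Big)dt .$$
This functional is continuous, and $\E_xe^{\nu J_f(Z)}\le1$ by \eqref{lin}. The Riesz representation theorem in $L^2(|\zeta|\zeta_k\,dt)$ gives $\sup_fJ_f=I$. Cover a compact subset of $\mathcal K$ by finitely many open sets, on each of which some $J_f$ exceeds a given number smaller than $\inf_{\mathcal K}I$. Chebyshev's inequality yields the claim.

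\emph{Step 3: $\inf_{\mathcal K}I\ge I_*-\ep$.} Let $\zeta\in\mathcal K$ with $I(\zeta)\le I_*$, and let $\eta>0$ be small. If $R$ is large enough, $[0,R]$ contains an interval of any prescribed length on which the action is as small as we wish. By \eqref{free}, \eqref{duh} and $\zeta_0\ge\delta|\zeta|$, we can multiply $\zeta$ by a constant so that, on some unit interval, $\|\zeta-\pi\|_1\le\eta$ and the action is at most $\eta$.

Shift this interval to $[0,1]$ and discard the earlier part of the path. On $[0,1]$, replace $\zeta$ by $(1-\chi)\pi+\chi\zeta$, where $\chi=3t^2-2t^3$. The new path starts from $\pi$, and $u$ becomes $\chi u+\chi'(\zeta-\pi)$. Its $k$--th coordinate is at least $\chi\zeta_k$, and at least $\chi(1-\chi)(\pi_k+\zeta_k)$. Since $\chi'^2\le36\chi(1-\chi)$, its action on $[0,1]$ is at most $C\eta$.

Follow $\zeta$ until $\zeta_0\le\delta|\zeta|$. From then on, multiply $\zeta_0$ by $(1-Bt)^2$, $0\le t\le1/B$, and keep $u_k=0$ for $k\ge1$. By Jensen's inequality, the mass stays above $e^{-1}-\delta\ge1/4$ times its value at the start of this last piece. The piece therefore costs at most $8\delta B$. We conclude that $I_*\le I(\zeta)+C\eta+C\sqrt\delta$.
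\epf

\section{Proof of Theorems \ref{th1} and \ref{th2}}

\noindent{\sc Proof of Theorem \ref{th1}} :
We have
\begin{equation}\label{block}
\inf_x\P_x(T_0\le t_*)\ge e^{-(1+o(1))\Phi}\quad\text{for some }t_*\le e^{o(\Phi)}\log(e+\theta).
\end{equation}
In case (ii) this is Corollary \ref{upper}(b). In case (i) it follows from Propositions \ref{relax} and \ref{fixup}; if the class which reaches $\NN_\eta$ is not class $0$, the click has already occurred. The Markov property now gives the upper bound.

In case (ii), the lower bound is Proposition \ref{stay}. In case (i), let $p_j=\P_\pi(\tau_\delta>j)$ and $\varpi=e^{-\nu(I_*-2\ep)}$. By Proposition \ref{fixlow}, $p_{R'}\to1$, and $p_{j+1}\ge p_j-\varpi p_{j-R'}$ for $j\ge R'$. For large $\nu$, an induction gives $p_{j-R'}\le3p_j$ and $p_{j+1}\ge(1-3\varpi)p_j$. Since $T_0\ge\tau_\delta$ and $\ep$ is arbitrary, the lower bound follows.
\epf

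\noindent{\sc Proof of Theorem \ref{th2}} :
Applying \eqref{block} to the recentred process gives $r_-\ge e^{-(1+o(1))\Phi}$.

For the converse fix $\ep\in(0,1/2)$, and let $\varpi=e^{-(1-\ep)\Phi}$ and $t_3=\lceil e^{\ep\Phi}\rceil$. In case (ii), call a time \emph{good} if the recentred state is then in $\G_\eta$. In case (i), call an integer time $j$ good if one class has been the best one, with frequency above $\delta$, throughout $[j-R',j]$. The constants are those of Propositions \ref{stay} and \ref{fixlow}, for a sufficiently small error.

By Proposition \ref{relax} and the second claim of Proposition \ref{fixlow}, any interval of length $C\Lambda$ contains a good time with conditional probability at least $e^{-C\Lambda^2}$. Let $t\ge t_3+R'$ be an integer, with $R'=0$ in case (ii). Since $\Lambda^2=o(\Phi)$, the interval $[t-t_3,t]$ contains a good time except with probability $\varpi$.

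The probability that such a good time is followed by a click before $t+1$ is at most $(t_3+2)\varpi$. In case (ii), use Proposition \ref{stay} at the first good time. In case (i), there must be a good $j\in[t-t_3,t]$ such that the best class falls to $\delta$ during $(j,j+1]$, and we use Proposition \ref{fixlow} at time $j-R'$.

Finally, $\kappa(t+1)-\kappa(t)$ is at most $\ell(t)+\theta$ plus the overshoot after time $t$. H\"older's inequality and Lemma \ref{lead}(b) give
$$r_+\le C_p\Lambda\big((t_3+3)\varpi\big)^{1-1/p}.$$
Take $p$ large and $\ep$ small.
\epf

\section{Proof of Theorem \ref{th3}}

In this section $\theta$ is large and $0\le\log\nu\le\theta$, so that $\Lambda\le3\theta$. By Lemma \ref{lead}(b), $r_\pm$ are also the lower and upper limits of $\E M_1(t)/t$. In particular $r_+\le\theta$. For $0<r\le\theta$ put
$$\Psi(\xi)=\theta\big(1-(1+\xi)e^{-\xi}\big),\qquad H(\xi)=\Psi(\xi)-r\xi^2/2,\qquad b=\log(\theta/r).$$
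Since $H'(\xi)=\xi(\theta e^{-\xi}-r)$, the maximum of $H$ on $[0,\infty)$ is
$$H_*(r)=H(b)=\theta-r(1+b+b^2/2),\qquad\text{and}\quad H_*'(r)=-b^2/2 .$$
The equation in Theorem \ref{th3} reads $H_*(\theta v)=\log\nu$.

\subsection{The lower bound}

The argument rests on the fact that an exponential tilt of $X$ has, on average, relative entropy at most about $\log\nu$.

\begin{proposition}\label{fastlow}
There is an absolute constant $C$ such that, if $1\le r<\theta$ and $H_*(r)\ge\log\nu+C\log\theta$, then $r_-\ge r$.
\end{proposition}

\bpf
Let $K(\xi)=\log G_t(e^{-\xi})$, a convex function of $\xi$. By \eqref{ito}, the drift of $K(\xi)$ is $q(\xi)-\theta(1-e^{-\xi})-D(\xi)$, and its bracket has density $2D(\xi)$, where
$$q(\xi)=M_1+K'(\xi)\in[0,\ell],\qquad D(\xi)=\frac{e^{K(2\xi)-2K(\xi)}-1}{2\nu}.$$
By convexity $D$ is nondecreasing. We have $-\xi M_1\le K(\xi)\le-\xi\kappa$. Localization then shows that $\E\int_0^tD<\infty$, so the martingale part is a true martingale.

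Let a bar denote the expectation averaged over $[0,t]$, and let $r_t=\E M_1(t)/t$. Since $\E\ell(t)$ is bounded, uniformly in $\xi\le b$ as $t\to\infty$,
$$\bar D(\xi)=\bar q(\xi)-\theta(1-e^{-\xi})+\xi r_t+o(1).$$
In particular $\bar D(b)\le C\theta\log\theta$ for large $t$. Integrating $\bar D(b)-\bar D(\xi)\ge0$ over $[0,b]$ gives
$$r_tb^2/2\ge\Psi(b)-\overline{bK'(b)-K(b)}-o(1).$$
By convexity, $bK'(b)-K(b)\le K(2b)-2K(b)=\log(1+2\nu D(b))$. By Jensen's inequality the average of this quantity is at most $\log\nu+C\log\theta$. Since $\Psi(b)=H_*(r)+rb^2/2$, the result follows.
\epf

\subsection{The upper bound}

We construct test functions which keep $M_1$ below a line of slope $r$. They vanish on the classes too far ahead of the bulk, which plays the role of the cutoff in the travelling wave heuristics \cite{tlk,rwc}.

\begin{proposition}\label{fastup}
There is an absolute constant $C_1$ such that, if $25\le r\le\theta$ and $H_*(r)+C_1\sqrt r\log^2\theta\le\log\nu$, then $r_+\le r+1$.
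\end{proposition}

\bpf
Put $a=r^{-1/2}$, $\delta=\theta^{-7}$, $\gamma=\theta^{-10}$ and $\tau=\theta^2$. We shall prove that, if $\kappa(0)=0$ and $\ell_0=M_1(0)\le\theta^4$, then
\begin{equation}\label{goal}
\E M_1(\tau)\le\ell_0+r\tau+5\theta .
\end{equation}
From any state the expected increment of $M_1$ over time $\tau$ is at most $\theta\tau$, and $\limsup_t\P(\ell(t)>\theta^4)\le C\theta^{-3}$. So \eqref{goal} implies $r_+\le r+5/\theta+C\theta^{-2}$.

\emph{Step 1: a supersolution.} Let $m(t)=\ell_0+3\theta+rt$ and $\mathcal Lf=\partial_tf+\A f+(m(t)-\theta)f$. Fix $T\in[1,\tau]$. For $t\le T$ and $\beta\ge0$ write
\begin{gather*}
\xi=T-t,\qquad y=k-m(T)+\theta(1-e^{-\xi}),\qquad h=e^{H(\xi)-\xi y},\\
E_\beta=\exp\big(-\beta y-\theta e^{-\xi}(e^{-\beta}-1+\beta)\big).
\end{gather*}
We have $\partial_t\log(hE_\beta)=r\xi+y+\theta e^{-\xi}(1-e^{-\beta})$, from which $\mathcal L(hE_\beta)=0$. Since $E_0=1$, the function
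$$\varphi=e^{\gamma\xi}(1+\delta^{-1}+E_a)-e^{-\gamma\xi}\delta^{-1}E_\delta$$
satisfies $\mathcal L(h\varphi)\le-\gamma|h\varphi|$. For $-6\le y\le-5$ we have $\varphi\le1+e^{6/5}+y+O(1/\theta)<0$. Define
$$f=h\varphi\quad\text{if }y\ge-6,\qquad f=\min(h\varphi,0)\quad\text{if }y<-6 .$$
Each $f(\cdot,k)$ is Lipschitz, and $\mathcal Lf\le-\gamma|f|$ for almost every $t$. Indeed, where $f=h\varphi$ we use $f(k+1)\le(h\varphi)(k+1)$. Elsewhere $f=0$ and $y+1<-5$, so that $\mathcal Lf=\theta f(k+1)\le0$.

\emph{Step 2: the size of $f$.} If $y<-6$ and $\varphi<0$, then $E_a<E_\delta/\delta$. This forces
$$|y|\le d(\xi):=a\theta e^{-\xi}+14a^{-1}\log\theta\le\theta .$$
Hence $|f|\le C\theta^7\exp(H(\xi)+\xi d(\xi))$ everywhere. Let $d_0=2ar+14a^{-1}\log\theta\le16\sqrt r\log\theta$. For $\xi\le b$ and $s=\theta e^{-\xi}$,
$$H(b)-H(\xi)\ge\xi\int_\xi^b(\theta e^{-\xi'}-r)\,d\xi'=\xi\big(s-r-r\log(s/r)\big)\ge\xi(as-2ar).$$
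So $H+\xi d\le H(b)+bd_0$ on $[0,b]$. For $\xi\ge b$ we have $d\le d_0$. Moreover $H'\le-r\xi/2$ beyond $b+1$, so $H+\xi d_0$ decreases beyond $\max(b+1,2d_0/r)\le C\log\theta$. Altogether $H+\xi d\le H_*(r)+C\sqrt r\log^2\theta$. If $C_1$ is large, then
\begin{equation}\label{size}
|f|\le\nu\theta^{-11}.
\end{equation}

At $t=T$ we have $h=1$ and $\varphi\ge1+(1-e^{-\delta y})/\delta$. Where $f=\varphi$ we know that $y\ge-\theta$, and elsewhere $f=0$ and $y<-6$. In both cases
\begin{equation}\label{term}
f(T,k)\ge y+\tfrac12-\delta y_+^2,\qquad y=k-m(T).
\end{equation}

\emph{Step 3: an exponential bound.} Let $\tilde m=m-\theta\one_{t<1}$, and
$$A_t=\int_0^t(M_1-\tilde m)_+\,ds,\qquad g_t=e^{-A_t-\theta(1-t)_+},\qquad Y_t=g_t\la X(t),f\ra .$$
By \eqref{ito}, the drift of $Y$ is at most $-(\tilde m-M_1)_+Y-\gamma g\la X,|f|\ra$. By \eqref{size}, its bracket has density at most $\theta^{-11}g\la X,|f|\ra$, and $|Y_0|\le\theta^{-11}$ because $\nu\le e^\theta$. In the drift of $e^{\theta Y}$, the term containing $\gamma$ absorbs the It\^o correction. Since $-\theta Ye^{\theta Y}\le1$, this drift is at most $(\tilde m-M_1)_+\le2\theta^4$. Hence
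$$\E e^{\theta Y_T}\le3\theta^6 .$$

\emph{Step 4: conclusion.} On the event $\{O\le\theta\}$ we have $A_1=0$ and $M_1-m\le\theta^3$ on $[0,\tau]$. In \eqref{term} we then have $\la X(T),y_+^2\ra\le2M_2(T)+2\theta^6$. If also $A_T<1$, it follows that
$$(M_1(T)-m(T))_+\le(3Y_T-\tfrac14)_++2\delta M_2(T)\le3e^{\theta(Y_T-1/12)}+2\delta M_2(T).$$
Integrating over $T\in[1,\tau]$, we obtain
$$\E[A_\tau\wedge1;\,O\le\theta]\le9\theta^8e^{-\theta/12}+2\delta(\ell_0+\theta\tau)\le C\theta^{-3}.$$
With \eqref{over}, this gives $\P(A_\tau\ge1)\le C\theta^{-3}$.

Let $\sigma$ be the first time in $[\tau-1,\tau]$ at which $M_1\le m+1$, with $\sigma=\tau$ if there is none. On $\{A_\tau<1\}$ such a time exists, and $M_1(\sigma)\le m(\tau)+1$. In any case $M_1(\sigma)\le\ell_0+\theta^3+O$. Therefore $\E M_1(\tau)\le\E M_1(\sigma)+\theta\le m(\tau)+\theta+C$, which proves \eqref{goal}.
\epf

\subsection{Conclusion}

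Let $r_*=\theta v$. The function $\theta-H_*$ is increasing, and it is at most $3r\log^2\theta$ for $r\ge1$. So the hypothesis of Theorem \ref{th3} implies $r_*\to\infty$. Fix $\ep>0$. If $r\to\infty$ and $(1+\ep)^2r\le\theta$, then
\begin{equation}\label{gap}
H_*(r)-H_*((1+\ep)r)\ge\frac{\ep r}2\log^2\frac\theta{(1+\ep)r}\gg\sqrt r\log^2\theta,
\end{equation}
as one sees by treating $r\le\sqrt\theta$ and $r>\sqrt\theta$ separately.

Taking $r=r_*/(1+\ep)^2$ in \eqref{gap} and in Proposition \ref{fastlow} gives $r_-\ge r_*/(1+\ep)^2$. If $(1+\ep)^2r_*\le\theta$, then \eqref{gap} with $r=r_*$ and Proposition \ref{fastup} give $r_+\le(1+\ep)r_*+1$. Otherwise $r_+\le\theta\le(1+\ep)^2r_*$. Hence $r_\pm\sim\theta v$, which is $\lambda v$ in the original time scale.
\epf

\end{document}
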